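# Wild algebras are controlled wild and undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Ringel's conjecture that every wild finite-dimensional algebra over an algebraically closed field is finitely controlled wild. A single indecomposable control module always suffices. Over an arbitrary field, we show that the module category of a wild algebra becomes strictly wild after factoring out one module. We also prove Prest's conjecture that wild algebras have undecidable theories of modules. This holds over every field, and also for the theory of finite-dimensional modules.

## 1. Introduction

Throughout, $A$ is a finite-dimensional algebra over a field $k$. Modules are finite-dimensional left modules unless stated otherwise. For a module $C$, let $[C]$ be the ideal of maps that factor through a finite direct sum of copies of $C$.

Kleiner and Reitenbach [KR, Theorem 5.4] describe differentiation of poset representations as an equivalence $S\text{-sp}/[C]\simeq S_p\text{-sp}$. Here $C$ is the sum of the indecomposable $S$-spaces that are full at $p$, and a width hypothesis ensures that there are finitely many of these. Thus one exposes a new matrix problem by factoring out finitely many objects. We show that this operation exposes the problem of pairs of matrices inside the module category of every wild algebra.

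Call $A$ **wild** if there are a finite field extension $L/k$ and an $A$–$L\langle x,y\rangle$-bimodule $P$, with $k$ acting centrally and free of finite rank $m$ on the right, such that
$$P\otimes M\cong P\otimes N\ \Longrightarrow\ M\cong N\qquad(M,N\in\operatorname{mod}L\langle x,y\rangle).\tag{1}$$
The usual definition [Dr] also requires that $L=k$ and that indecomposability be preserved. We will not need these extra conditions.

Wildness says nothing about the additional morphisms between the modules $P\otimes M$. Two long-standing conjectures concern this gap.

* **Ringel's conjecture** ([R1]; see also [ZX, §1.3]). Over an algebraically closed field, every wild algebra is finitely controlled wild. That is, the conclusion of Theorem A below holds for some module $U$, not necessarily indecomposable.
* **Prest's conjecture** [P1, p. 350]. The first-order theory of modules over a wild algebra is undecidable.

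**Previous results.** Han [Ha] gave a covering criterion for controlled wildness. He applied it to algebras with radical square zero, algebras with zero relations, local algebras and $p$-group algebras. Drozd announced in 2007 that wild algebras are controlled wild (see [R2]), but to my knowledge no proof has been published.

Undecidability was known for five subspaces [Ba] and for strictly wild algebras [P2]. The most general result, due to Gregory and Prest [GP], covers finitely controlled wild algebras. Recently Chen, Chen, Wen and Xia [CCWX] proved that a wild algebra over an algebraically closed field has, in some dimension, infinitely many indecomposables not fixed by the Auslander–Reiten translation. This was a known consequence of Ringel's conjecture (see [ZX, §1.3]).

**New results.**

**Theorem A.** *Let $k$ be algebraically closed and $A$ wild. There are an indecomposable $A$-module $U$ and a faithful functor $F:\operatorname{mod}k\langle x,y\rangle\to\operatorname{mod}A$, given by a bimodule that is free of finite rank over $k\langle x,y\rangle$, such that for all $M,N$*
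$$\operatorname{Hom}_A(FM,FN)=F\operatorname{Hom}(M,N)\oplus[U](FM,FN),\qquad [U](FM,FN)\subseteq\operatorname{rad}(FM,FN).$$

**Theorem B.** *Let $k$ be any field and $A$ wild. There are a finite field extension $k'/k$, an $A$-module $C$, and a fully faithful $k$-linear functor $\operatorname{mod}k'\langle x,y\rangle\to(\operatorname{mod}A)/[C]$.*

This is controlled wildness in the sense of Ringel and Schmidmeier [RS]. The extension $k'$ cannot be avoided, since $A$ may itself be an algebra over a larger field.

**Theorem C.** *Let $k$ be any field and $A$ wild. The first-order theory of all $A$-modules, of arbitrary dimension, is undecidable. So is the theory of finite-dimensional $A$-modules.*

The sentences used in Theorem C involve a fixed finite set of elements of $A$, so no computability assumption on $k$ is needed. We do not address the converse conjecture that tame algebras have decidable theories.

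**Method.** All three theorems come from a description of wildness in terms of one module and a few of its self-extensions. Write $g\xi$ for the pushout and $\xi f$ for the pullback of an extension class $\xi$. Put
$$V_W(X)=\{\xi\in\operatorname{Ext}^1_A(X,X):\ \xi f=0\text{ and }g\xi=0\text{ for all }f:W\to X,\ g:X\to W\}.$$

**Definition.** For $r\ge1$, an **$r$-frame** consists of modules $X,Y$ and classes $\xi_0,\dots,\xi_r\in\operatorname{Ext}^1_A(X,X)$ such that:

* **(F1)** $X$ is indecomposable and is not a direct summand of $Y$;
* **(F2)** $\xi_j\in V_Y(X)$ for all $j$;
* **(F3)** $h\xi_j=\xi_jh$ for all $j$ and all $h\in\operatorname{End}X$;
* **(F4)** if $\sum h_j\xi_j=0$ with $h_j\in\operatorname{End}X$, then all $h_j\in[Y]$.

**Theorem D.** *Over any field, the following are equivalent: (i) $A$ is wild; (ii) $A$ has an $r$-frame for every $r$; (iii) $A$ has a $2$-frame.*

We find frames by induction on dimension, passing from $X$ to the submodule $(\operatorname{rad}\operatorname{End}X)X$. In the absence of frames this gives a linear bound on the number of parameters of modules, whereas wildness forces quadratic growth. Induction through this submodule, combined with naturality of first-order deformations, also appears in [CCWX, §2], where it is applied to modules with $X\cong\tau X$. Step 2 of Section 4 is closely related to that argument.

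Sections 2 and 3 prove Theorem A. Sections 4 and 5 construct frames over other fields, and Section 6 proves Theorems B, C and D.

## 2. The extensions attached to a frame

For an indecomposable module $X$, put $J=\operatorname{rad}\operatorname{End}X$ and $JX=\sum_{h\in J}\operatorname{im}h$.

**Lemma 2.1.** *We have $\dim X-\dim JX\ge\dim(\operatorname{End}X/J)$ and $[JX](X,X)=J$. In particular, $J$ annihilates $V_{JX}(X)$ on both sides.*

*Proof.* Since $J$ is nilpotent, $X/JX$ is a nonzero vector space over the division algebra $\operatorname{End}X/J$. This gives the inequality. Every element of $J$ factors through $JX$. The identity is not in $[JX]$, because $X$ is too large to be a summand of $JX$. ∎

For the rest of this section fix an $r$-frame, and put $D=\operatorname{End}X/[Y](X,X)$. This is a nonzero local algebra. For an $A$-module $N$ of arbitrary dimension, define the right $D$-module
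$$H(N)=\operatorname{Hom}(X,N)/[Y](X,N)$$
and the $k$-linear relation
$$R(N)=\Big\{(\bar f_0,\dots,\bar f_r)\in H(N)^{r+1}:\ \sum f_j\xi_j=0\text{ in }\operatorname{Ext}^1(X,N)\Big\}.$$
The relation is well defined by (F2). Both $H$ and $R$ are functorial in $N$.

A **pencil** is a tuple $a=(a_0,\dots,a_r)$ of homomorphisms $D^{(I)}\to D^{(I')}$ of free right $D$-modules such that $a_0$ is injective and $\sum\operatorname{im}a_j=D^{(I')}$. It is *finite* if $I$ and $I'$ are finite.

The space $\operatorname{Ext}^1(X^{(I)},X^{(I')})$ consists of the column-finite matrices over $\operatorname{Ext}^1(X,X)$. By (F2), the matrix $\eta_a=\sum a_j\xi_j$ is well defined. Represent it by
$$0\to X^{(I')}\xrightarrow{i_a}E(a)\xrightarrow{p_a}X^{(I)}\to0.$$
By (F2), every map $Y\to X^{(I)}$ lifts to $E(a)$. For finite $a$, every map $X^{(I')}\to Y$ extends to $E(a)$. When $Y=0$ and $D=k$, this is the classical construction of modules from self-extensions of a brick.

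**Lemma 2.2.** *The map $i_a$ induces an isomorphism $D^{(I')}\cong H(E(a))$, under which*
$$R(E(a))=\{(a_0w,\dots,a_rw):w\in D^{(I)}\}.$$

*Proof.* Let $f:X\to E(a)$. Then $\eta_ap_af=0$, so (F3) and (F4) give $a_0\overline{p_af}=0$. Hence $p_af\in[Y]$. Since maps from $Y$ lift along $p_a$, there is $f'\in[Y]$ with $p_af'=p_af$. Then $f-f'$ factors through $i_a$. This proves surjectivity.

Now let $f_0,\dots,f_r:X\to X^{(I')}$. By the long exact sequence, $\sum i_af_j\xi_j=0$ if and only if $\sum f_j\xi_j=\eta_aw$ for some $w:X\to X^{(I)}$. By (F3) and (F4), this equation says that
$$\bar f_j=a_j\bar w\quad\text{for all }j.\tag{2}$$
Suppose that $f:X\to X^{(I')}$ satisfies $i_af\in[Y]$. Then $i_af\xi_1=0$, so (2) applies to $(0,f,0,\dots,0)$. Since $a_0$ is injective, $\bar w=0$, and hence $\bar f=0$. This proves injectivity. The description of $R(E(a))$ is now (2). ∎

**Proposition 2.3.** *For finite pencils $a,b$, the functor $H$ induces an isomorphism*
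$$\frac{\operatorname{Hom}(E(a),E(b))}{[X\oplus Y]}\ \cong\ \{u:\ \text{there is }v\text{ with }ua_j=b_jv\text{ for all }j\},$$
*where $u,v$ are matrices over $D$ of the appropriate sizes. Moreover, $H(g)=0$ for every $g:E(a)\to X$.*

*Proof.* For $h:E(a)\to E(b)$, the map $u=H(h)$ preserves $R$. Lemma 2.2 then supplies $v$, one column at a time. Conversely, given $u$ and $v$, lift them to matrices $\tilde u,\tilde v$ over $\operatorname{End}X$. Then $\tilde u\eta_a=\eta_b\tilde v$, so they extend to a morphism of extensions. Its middle map $h$ satisfies $H(h)=u$.

Suppose that $H(h)=0$, that is, $hi_a\in[Y]$. Since maps to $Y$ extend along $i_a$, there is $h'\in[Y]$ with $h'i_a=hi_a$. Then $h-h'$ factors through $p_a$, so $h\in[X\oplus Y]$.

Conversely, $H$ kills $[Y]$, so it remains to prove the last assertion. For $g:E(a)\to X$ we have $gi_a\eta_a=0$. By (F4), $\overline{gi_a}\,a_j=0$ for all $j$. The images of the $a_j$ generate $D^{(I')}$, so $\overline{gi_a}=0$ and $H(g)=0$. ∎

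We need two examples.

**The module $U$.** Let $e_0,\dots,e_r:D\to D^{r+1}$ be the coordinate inclusions, and put $U=E(e)$. Thus there is an exact sequence $0\to X^{r+1}\to U\to X\to0$.

**The functor $F$.** Let $\pi:A\to\operatorname{End}_kX$ be the action, and choose cocycles $z_j:A\to\operatorname{End}_kX$ representing $\xi_j$. For a $k\langle x_1,\dots,x_r\rangle$-module $M$ of arbitrary dimension, let $c\in A$ act on $FM=(X\otimes_kM)^2$ by
$$\begin{pmatrix}\pi(c)\otimes1& z_0(c)\otimes1+\sum_{j\ge1}z_j(c)\otimes x_j\\0&\pi(c)\otimes1\end{pmatrix}.$$
Then $F$ is the tensor functor of a bimodule that is free of rank $2\dim X$. The module $FM$ is $E(a)$ for the pencil $a=(1,x_1,\dots,x_r)$ on $D\otimes_kM$. By Lemma 2.2, naturally in $M$,
$$H(FM)=D\otimes_kM,\qquad R(FM)=\{(w,x_1w,\dots,x_rw):w\in D\otimes_kM\}.\tag{3}$$

## 3. Algebraically closed fields

In this section $k$ is algebraically closed. Let $\mathcal M_d$ be the variety of $A$-module structures on $k^d$, and let $\mathcal M_{d,u}$ be the locally closed subset where $\dim\operatorname{End}X=u$. For $X\in\mathcal M_{d,u}$, both the $\mathrm{GL}_d$-orbit of $X$ and the space of coboundaries $A\to\operatorname{End}_kX$ have dimension $d^2-u$.

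**Lemma 3.1.** *Let $W$ be a module. Let $Z\subseteq\mathcal M_{d,u}$ be a reduced locally closed subvariety on which $\dim\operatorname{Hom}(W,-)$ and $\dim\operatorname{Hom}(-,W)$ are constant. Then the local dimension of $Z$ at any point $X$ satisfies*
$$\dim_XZ\le\dim V_W(X)+d^2-u.$$

*Proof.* A tangent vector $z$ to $Z$ at $X$ defines a module $X_z$ on $k[\varepsilon]^d$, where $\varepsilon^2=0$. It is a self-extension of $X$ with cocycle $z$. The kernel of $z\mapsto[z]$ consists of coboundaries, so it suffices to show that $[z]\in V_W(X)$.

The spaces $\operatorname{Hom}(W,X)$ and $\operatorname{Hom}(X,W)$ are kernels of matrices of regular functions that have constant rank on the reduced variety $Z$. They therefore form vector bundles, and each of their elements extends to a local section.

Evaluate such sections at the $k[\varepsilon]$-point $z$. Every $f:W\to X$ then lifts to a map $W\to X_z$, so $[z]f=0$. Every $g:X\to W$ lifts to an $A[\varepsilon]$-linear map $X_z\to W[\varepsilon]$. The coefficient of $\varepsilon$ in this map is an $A$-linear map $X_z\to W$ whose restriction to $\varepsilon X_z\cong X$ is $g$. Hence $g[z]=0$. ∎

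Every indecomposable module $Y_0$ has a minimal left almost split map $\alpha:Y_0\to Y_0'$ [ARS, Chapter V]. This map is not a split monomorphism, and every map from $Y_0$ that is not a split monomorphism factors through it. For any module $Y$, let $Y'$ be the direct sum of the $Y_0'$ over the indecomposable summands $Y_0$ of $Y$.

**Proposition 3.2.** *Let $A$ be wild and $r\ge1$. There is an indecomposable module $X$ such that $\dim V_{Y\oplus Y'}(X)>r$, where $Y=JX$.*

*Proof.* Put $\mu(d)=\max_u(\dim\mathcal M_{d,u}-d^2+u)$, taken over the nonempty strata.

We use the following form of the theorem on fibre dimensions. Let $Z$, $Z'$ and $\Omega\subseteq Z\times Z'$ be constructible. If all fibres of $\Omega\to Z$ are nonempty of dimension at least $e'$, and all fibres of $\Omega\to Z'$ have dimension at most $e$, then
$$\dim Z-e\le\dim Z'-e'.\tag{4}$$
All sets below are constructible by Chevalley's theorem, since they are defined by first-order conditions on matrix entries. Note here that, for indecomposable $X$, the submodule $JX$ is the span of the images of the nilpotent endomorphisms.

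*Lower bound.* For some $u$, the set $Z$ of pairs $M$ of $n\times n$ matrices with $P\otimes M\in\mathcal M_{mn,u}$ has dimension $2n^2$. Take $Z'=\mathcal M_{mn,u}$ and $\Omega=\{(M,X):P\otimes M\cong X\}$. We may take $e'=(mn)^2-u$ and, by (1), $e=n^2$. Hence
$$\mu(mn)\ge n^2.\tag{5}$$

*Upper bound.* Suppose that the proposition is false. We show by induction that $\mu(d)\le rd$, starting with $\mu(0)=0$. For $d>0$, the stratum $\mathcal M_{d,u}$ is a finite union of sets $Z$ of two kinds.

A set of the first kind consists of the $X\cong X_1\oplus X_2$ with $(X_1,X_2)\in Z'=\mathcal M_{d_1,u_1}\times\mathcal M_{d_2,u_2}$, for fixed $d_i>0$ and $u_i$. Apply (4) to the relation $X\cong X_1\oplus X_2$, with $e=d^2-u$ and $e'=\sum(d_i^2-u_i)$. This gives
$$\dim Z-d^2+u\le\mu(d_1)+\mu(d_2)\le rd.$$

A set of the second kind consists of the indecomposable $X$ with $JX\cong Y$ for some $Y\in Z'=\mathcal M_{d_1,u_1}$, for fixed $d_1<d$ and $u_1$. Let $\Omega$ be the relation $JX\cong Y$. Its fibre over a given $Y$ is a finite union of subvarieties to which Lemma 3.1 applies with $W=Y\oplus Y'$. By our assumption, this fibre has dimension at most $e=r+d^2-u$. With $e'=d_1^2-u_1$, inequality (4) gives
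$$\dim Z-d^2+u\le\mu(d_1)+r\le rd.$$

Thus $\mu(d)\le rd$ for all $d$. This contradicts (5) for $n>rm$. ∎

### Proof of Theorem A

Take $X$ and $Y=JX$ from Proposition 3.2 with $r=2$, and choose linearly independent $\xi_0,\xi_1,\xi_2\in V_{Y\oplus Y'}(X)$. Since $\operatorname{End}X=k\oplus J$, Lemma 2.1 shows that these data form a $2$-frame with $D=k$. Let $F$ and $U$ be as in Section 2. By (3) and Proposition 2.3, $F$ is faithful and
$$\operatorname{Hom}(FM,FN)=F\operatorname{Hom}(M,N)\oplus[X\oplus Y](FM,FN).$$

*Step 1: for a finite pencil $a$, the modules $E(a)$ and $X\oplus Y$ have no common indecomposable summand.*

There is no split epimorphism $g:E(a)\to X$, because $H(g)=0$ and $H(X)\ne0$.

Let $Y_0$ be an indecomposable summand of $Y$, with left almost split map $\alpha:Y_0\to Y_0'$. Since $Y_0\not\cong X$, every map from $Y_0$ to a power of $X$ factors through $\alpha$. Given $j:Y_0\to E(a)$, write $p_aj=\beta\alpha$. The classes $\xi_i$ lie in $V_{Y'}(X)$, so $\beta$ lifts to $\tilde\beta:Y_0'\to E(a)$. Now $j-\tilde\beta\alpha$ factors through $i_a$, and hence through $\alpha$. So $j$ factors through $\alpha$ and is not a split monomorphism. This proves Step 1.

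It follows that $[X\oplus Y](E(a),E(b))$ lies in the radical for all finite pencils $a,b$. By Proposition 2.3, $\operatorname{End}U/[X\oplus Y]=k$. Hence $U$ is indecomposable.

*Step 2: $[U](FM,FN)=[X\oplus Y](FM,FN)$.*

Modulo $[X\oplus Y]$, a map $FM\to U$ is given by matrices $u,v$ with $u=e_0v$, $ux=e_1v$ and $uy=e_2v$. Then $e_0vx=e_1v$, which forces $v=0$ and $u=0$. So every map $FM\to U$ lies in $[X\oplus Y]$. This proves one inclusion.

For the other, let $n=\dim N$ and write $FN=E(b)$ with $b=(1,x,y)$. There is a morphism of extensions with middle map $\varphi:U^n\to FN$ that is the identity on the quotients $X^n$ and is $(1,x,y):(X^n)^3\to X^n$ on the submodules. The latter map is a split epimorphism, so $i_b$ factors through $\varphi$.

Given $g:Y\to FN$, lift $p_bg$ to $\tilde g:Y\to U^n$. Then $g-\varphi\tilde g$ factors through $i_b$, so $g$ factors through $\varphi$. By Lemma 2.2, every map $X\to FN$ factors through $i_b$ modulo $[Y]$, so it too factors through $\varphi$. This proves the other inclusion, and the theorem. ∎

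## 4. Frames over infinite fields

Over an imperfect field, the subvarieties used above need not have enough separable points. We replace them by differentiating modules with respect to parameters.

**Proposition 4.1.** *If $k$ is infinite and $A$ is wild, then $A$ has an $r$-frame for every $r$.*

*Proof.* Let $K=k(t_1,\dots,t_\nu)$, with $\nu$ to be chosen, and put $A_K=K\otimes_kA$. An $A_K$-module $X$ with a basis is given by a $k$-algebra map $\pi:A\to M_d(K)$. For $\partial\in\operatorname{Der}_kK$, the entrywise derivative $\partial\pi$ is a cocycle. This defines a $K$-linear Kodaira–Spencer map
$$\kappa_X:\operatorname{Der}_kK\to\operatorname{Ext}^1_{A_K}(X,X).$$
Let $f:X\to X_1$ be a homomorphism. Differentiating $f\pi=\pi_1f$ gives
$$f(\partial\pi)-(\partial\pi_1)f=\pi_1(\partial f)-(\partial f)\pi.$$
The right side is a coboundary. Hence
$$f\,\kappa_X(\partial)=\kappa_{X_1}(\partial)\,f.\tag{6}$$
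In particular, $\rho(X)=\operatorname{rank}\kappa_X$ does not depend on the basis. Also $\rho(X_1\oplus X_2)\le\rho(X_1)+\rho(X_2)$.

*Step 1: for suitable $\nu$, some module satisfies $\rho(X)>r\dim_KX$.*

Put $l=[L:k]$ and choose $n>rm$. Identify $M_n(L)^2$ with $k^\nu$, where $\nu=2ln^2$. A point $t\in k^\nu$ is an $L\langle x,y\rangle$-module $M_t$. The modules $P\otimes M_t$ form a polynomial family $\pi:A\to M_d(k[t_1,\dots,t_\nu])$ with $d=lmn$. Let $X$ be its generic member.

For $t,v\in k^\nu$, the point $t+\varepsilon v$ defines a self-extension of $M_t$. Its image under $P\otimes-$ has cocycle $(\partial_v\pi)(t)$. Suppose that this image splits. By (1), the original extension has middle term isomorphic to $M_t\oplus M_t$. It therefore splits, as one sees by applying $\operatorname{Hom}(M_t,-)$ and counting dimensions. So $v=([g,x],[g,y])$ for some $g\in M_n(L)$.

Such vectors $v$ form a space of dimension at most $ln^2$. Hence at every $t\in k^\nu$ the partial derivatives of $\pi$ span a space of dimension at least $ln^2$ modulo coboundaries. This dimension is the difference of the ranks of two polynomial matrices. Since $k$ is infinite, both ranks take their generic values at some $k$-point. Thus $\rho(X)\ge ln^2>rd$.

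*Step 2: $A_K$ has an $r$-frame.*

Choose $X$ of least dimension with $\rho(X)>r\dim_KX$. By subadditivity it is indecomposable. Put $Y=JX$, $\Delta=\operatorname{End}X/J$ and $V=\kappa_X(\ker\kappa_Y)$. Minimality and Lemma 2.1 give
$$\dim_KV\ge\rho(X)-\rho(Y)>r(\dim_KX-\dim_KY)\ge r\dim_K\Delta.$$
By (6), we have $V\subseteq V_Y(X)$, and the elements of $V$ commute with $\operatorname{End}X$. Since $J$ kills $V$, the left $\operatorname{End}X$-module generated by $V$ is a $\Delta$-vector space. By the inequality, its dimension over $\Delta$ exceeds $r$. So $V$ contains $\Delta$-independent elements $\xi_0,\dots,\xi_r$, and these give a frame.

*Step 3: specialization.*

Replace (F1) for the moment by the weaker condition (F1′): $1_X\notin[Y]$. The spaces $\operatorname{Hom}$, $\operatorname{Ext}^1$ and
$$[Y](X,X)=\operatorname{im}\big(\operatorname{Hom}(Y,X)\otimes\operatorname{Hom}(X,Y)\to\operatorname{End}X\big)$$
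commute with field extension. So (F1′) and (F2)–(F4) are preserved and reflected by field extension.

These conditions, together with the module and cocycle equations, are first-order conditions on the matrix entries of $X$, of $Y$, and of cocycles representing the $\xi_j$. By quantifier elimination for algebraically closed fields, they are equivalent to a Boolean combination of finitely many polynomial equations over $k$.

Our entries are rational functions of $t_1,\dots,t_\nu$. Choose a $k$-point at which they are all defined, and at which those of the finitely many polynomial expressions that are nonzero in $K$ remain nonzero. Specializing there gives $A$-modules and classes that satisfy (F1′) and (F2)–(F4).

Finally, choose a primitive idempotent $\epsilon\in\operatorname{End}X$ outside $[Y]$. It commutes with every $\xi_j$. Hence the modules $\epsilon X$, $Y$ and the classes $\epsilon\xi_j\epsilon$ satisfy (F1)–(F4). ∎

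## 5. Frames over finite fields

Let $k=\mathbb F_q$. For $s\ge1$, put $Q=q^s$, $k_s=\mathbb F_Q$ and $A_s=k_s\otimes_kA$. For $A_s$-modules, dimensions are taken over $k_s$, and $V_W(X)$ is computed over $A_s$.

**Lemma 5.1.** *Given $d,e,r$, there is a constant $\beta$ with the following property. For every $s$ and every $A_s$-module $W$ of dimension at most $e$, at most $\beta Q^r$ isomorphism classes of $d$-dimensional $A_s$-modules $X$ satisfy $\dim V_W(X)\le r$.*

*Proof.* We use two standard consequences of Bézout's inequality [HS, Proposition 2.3].

* The degrees of the components of a subset of $\mathbb A^\nu$ cut out by polynomials of degree at most $\delta$ sum to at most $\delta^\nu$.
* An irreducible affine variety over $\bar k$ of degree $\delta'$ and dimension $j$ has at most $\delta'Q^j$ points with coordinates in $\mathbb F_Q$.

Over $\bar k$, stratify $\mathcal M_d$ by $u=\dim\operatorname{End}X$, $\dim\operatorname{Hom}(W,X)$ and $\dim\operatorname{Hom}(X,W)$. Each stratum is open in a closed set defined by the module equations and by minors. The number of strata and the degrees of these equations are bounded independently of $s$ and $W$.

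The space $V_W(X)$ commutes with field extension. So by Lemma 3.1, the modules to be counted lie on components of their strata of dimension at most $r+d^2-u$. In each stratum they therefore account for $O(Q^{r+d^2-u})$ points. Each isomorphism class in that stratum contains
$$|\mathrm{GL}_d(k_s)|/|\operatorname{Aut}X|\ge Q^{d^2-u}/4$$
points. The bound follows. ∎

**Proposition 5.2.** *If $k$ is finite and $A$ is wild, then $A$ has an $r$-frame for every $r$.*

*Proof.* Suppose that $A$ has no $r$-frame. For $\sigma\in\operatorname{Gal}(k_s/k)$, let $X^\sigma$ be the twist of an $A_s$-module $X$. Call $X$ **primitive** if $\operatorname{End}_{A_s}X/\operatorname{rad}=k_s$ and $X^\sigma\not\cong X$ for all $\sigma\neq1$.

*Step 1: primitive modules.*

Every $A$-linear map between $A_s$-modules is uniquely a sum of semilinear $A$-maps, one for each $\sigma$. Let $X$ be primitive. Its non-bijective semilinear endomorphisms span an ideal $J$ with $\operatorname{End}_AX=k_s\oplus J$. This ideal is nilpotent by the Harada–Sai lemma [ARS, Chapter VI], applied to the modules $X^\sigma$. So $X$ is indecomposable over $A$, and $J=\operatorname{rad}\operatorname{End}_AX$. The module $Y=JX$ is a proper $A_s$-submodule of $X$.

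Put $V=\bigcap_\sigma V_{Y^\sigma}(X)$. The restriction map $\operatorname{Ext}^1_{A_s}(X,X)\to\operatorname{Ext}^1_A(X,X)$ is injective, since the $k_s$-linear component of a splitting is a splitting.

Decomposing maps into semilinear components shows that the elements of $V$ satisfy (F2) over $A$. They commute with $k_s$ and are killed by $J$ on both sides, so they satisfy (F3). Any $r+1$ of them that are independent over $k_s$ would therefore give an $r$-frame for $A$. Hence $\dim V\le r$.

Let $d=\dim X$ and $\nu=d^2\dim_kA$. Since $\dim\operatorname{Ext}^1_{A_s}(X,X)\le\nu$, at most $\nu$ terms are needed in the intersection defining $V$. So $V=V_W(X)$ for some $W=Y^{\sigma_1}\oplus\dots\oplus Y^{\sigma_\nu}$.

For a given $Y$ there are at most $s^\nu$ choices of $W$. By Lemma 5.1, at most $\beta s^\nu Q^r$ isomorphism classes of primitive $d$-dimensional modules have $JX\cong Y$, where $\beta$ is independent of $s$ and $Y$.

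*Step 2: upper bound.*

Let $n_d(s)$ be the number of isomorphism classes of $d$-dimensional $A_s$-modules. Write $f\preceq g$ if $f(s)/g(s)$ is bounded by a polynomial in $s$. We show by induction on $d$ that
$$n_d(s)\preceq Q^{rd}.\tag{7}$$
The case $d=0$ is clear. For $d>0$ there are four kinds of modules.

1. The decomposable modules number at most $\sum_{0<e<d}n_e(s)n_{d-e}(s)\preceq Q^{rd}$.
2. Suppose that $X$ is indecomposable and $\operatorname{End}X/\operatorname{rad}=k_{se}$ with $e>1$. By the Wedderburn–Malcev theorem, $X$ is the restriction of an $A_{se}$-module of dimension $d/e$. These modules number at most $\sum_{e\mid d,\,e>1}n_{d/e}(se)\preceq Q^{rd}$.
3. By Step 1, the primitive modules number at most $\beta s^\nu Q^r\sum_{e<d}n_e(s)\preceq Q^{rd}$.
4. Any remaining $X$ is absolutely indecomposable and has a nontrivial stabilizer in $\operatorname{Gal}(k_s/k)$. Let $k_{s'}$ be the fixed field of this stabilizer. The orbit of $X$ over $\bar k$ is stable under the Frobenius of $k_{s'}$, so it has a $k_{s'}$-point $X_1$ by Lang's theorem. By the Noether–Deuring theorem, $X\cong k_s\otimes_{k_{s'}}X_1$. The choice of $k_{s'}$ makes $X_1$ a primitive $A_{s'}$-module. Summing the bound in case 3 over the divisors $s'$ of $s$ again gives $\preceq Q^{rd}$.

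This proves (7).

*Step 3: lower bound.*

Fix $n>rm$ and take $s$ with $L\subseteq k_s$. There are at least $Q^{2n^2}/Q^{n^2}=Q^{n^2}$ isomorphism classes of $n$-dimensional $k_s\langle x,y\rangle$-modules $M$. Each gives an $A_s$-module $P\otimes M$ of dimension $mn$.

If $P\otimes M\cong P\otimes M_1$, then $M\cong M_1$ over $L\langle x,y\rangle$ by (1). So $M_1$ is a direct summand of $k_s\otimes_LM_1\cong k_s\otimes_LM$. The latter module has at most $ns$ indecomposable summands, and $M_1$ has at most $n$. For a given $M$, this leaves at most $(ns+1)^n$ possibilities for $M_1$. Therefore
$$n_{mn}(s)\ge Q^{n^2}/(ns+1)^n.$$
For large $s$ this contradicts (7). ∎

## 6. Proofs of Theorems B, C and D

### Proof of Theorem D

Propositions 4.1 and 5.2 give (i)⇒(ii), and (ii)⇒(iii) is trivial. Given a $2$-frame, let $F$ be the functor of Section 2. By (3), an isomorphism $FM\cong FN$ gives $M^{\dim D}\cong N^{\dim D}$ as $k\langle x,y\rangle$-modules. Hence $M\cong N$ by Krull–Schmidt, and $A$ is wild. ∎

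### Proof of Theorem B

Take a $3$-frame. The algebra $D$ may be noncommutative and may have a nonzero radical $\mathfrak m$. We deal with both by using Kronecker representations.

Put $\Delta=D/\mathfrak m$ and $S=\{w\in D:\mathfrak mw=w\mathfrak m=0\}$. Then $S$ is a nonzero $\Delta$-bimodule. Let $w_1,\dots,w_h$ be a $k$-basis of $S$, and put
$$k'=\{(\lambda,\mu)\in\Delta\times\Delta:\ \lambda w=w\mu\text{ for all }w\in S\}.$$
This is a subalgebra of $\Delta\times\Delta$, and its first projection is injective. For $(\lambda,\mu)\in k'$, $\delta\in\Delta$ and $w\in S$, we have $\lambda\delta w=\delta w\mu=\delta\lambda w$. So $\lambda$ is central in $\Delta$. Thus $k'$ is a finite field extension of $k$, and $S$ is a $k'$-vector space.

Let $l=h+2$. Let $\mathcal K$ be the category of representations $G=(G_1,G_2;c_1,\dots,c_l)$, where $G_1,G_2$ are free right $D$-modules of finite rank and the $c_j:G_1\to G_2$ are $D$-linear.

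*Step 1: there is a fully faithful $k$-linear functor $\Psi:\mathcal K\to(\operatorname{mod}A)/[X\oplus Y]$.*

Regard each $c_j$ as an endomorphism of $G_1\oplus G_2$, and let $c_0$ be the projection onto $G_1$. On $(G_1\oplus G_2)^{l+1}$ take the pencil
$$a(G)=\big(1,\ s_+,\ s_-,\ \operatorname{diag}(c_0,\dots,c_l)\big),$$
where $s_\pm$ are the upper and lower block shifts.

The two shifts generate all block matrix units. So a map commuting with them has the form $\operatorname{diag}(g,\dots,g)$. It also commutes with the last operator exactly when $g$ is a morphism in $\mathcal K$. By Proposition 2.3, $\Psi G=E(a(G))$ defines the required functor.

Let $O=(D,D;0,\dots,0)$ and $C=X\oplus Y\oplus\Psi O$. Since $\Psi$ is additive and fully faithful, it induces a fully faithful functor $\mathcal K/[O]\to(\operatorname{mod}A)/[C]$.

*Step 2: $\operatorname{mod}k'\langle x,y\rangle$ embeds fully in $\mathcal K/[O]$.*

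For a module $M$ given by matrices $x,y\in M_n(k')$, put
$$G(M)=(D^n,D^n;\ w_1I,\dots,w_hI,\ xw_1,\ yw_1).$$
Here $xw_1$ is the matrix with entries $x_{ij}w_1\in S$, and similarly for $yw_1$.

Let $M'$ be given by $x',y'$, and consider a pair $(g_1,g_2)$ of matrices over $D$. It intertwines the first $h$ maps of $G(M)$ and $G(M')$ exactly when its reduction $(\bar g_2,\bar g_1)$ modulo $\mathfrak m$ is a matrix $f$ over $k'$. It then intertwines the last two maps exactly when $fx=x'f$ and $fy=y'f$. We obtain a surjection
$$\operatorname{Hom}_{\mathcal K}(G(M),G(M'))\to\operatorname{Hom}(M,M')$$
that is compatible with composition. Its kernel consists of all pairs of matrices over $\mathfrak m$.

It remains to identify this kernel with $[O]$. Since $\mathfrak mS=S\mathfrak m=0$, a pair in the kernel factors as
$$G(M)\xrightarrow{(1,g_2)}\big(G(M)_1,G(M')_2;0,\dots,0\big)\xrightarrow{(g_1,1)}G(M').$$
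The middle object is a summand of a power of $O$. Conversely, a morphism that factors through a power of $O$ satisfies $g_2w_1=0$. Then $\bar g_2=0$, and hence $f=0$. ∎

### Proof of Theorem C

Let $\Gamma$ be a finitely presented group on $r\ge1$ generators, and take an $r$-frame. In this proof modules may have arbitrary dimension.

We first check that $H(N)$ and $R(N)$ are definable, uniformly in $N$. A finite presentation of a finite-dimensional module $X_1$ identifies $\operatorname{Hom}(X_1,N)$ with the solution set in $N$ of a finite system of $A$-linear equations. For a map $X_1\to X_2$ of finite-dimensional modules, the image of $\operatorname{Hom}(X_2,N)\to\operatorname{Hom}(X_1,N)$ is then defined by an existential formula.

The subspace $[Y](X,N)$ is such an image, for the map $X\to Y^h$ whose components form a basis of $\operatorname{Hom}(X,Y)$. The set of tuples with $\sum f_j\xi_j=0$ is such an image for the inclusion $X^{r+1}\to U$. These definitions involve only finitely many elements of $A$.

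There is therefore a first-order sentence $\theta$ that says:

> $R(N)$ is the graph of a map $(T_1,\dots,T_r):H(N)\to H(N)^r$, each $T_j$ is bijective, and the $T_j$ satisfy the defining relations of $\Gamma$.

From a group word $w$ we can compute the sentence
$$\sigma_w:\qquad\theta\ \longrightarrow\ \big(w(T_1,\dots,T_r)=1\text{ on }H(N)\big).$$

If $w=1$ in $\Gamma$, then $\sigma_w$ holds in every module. Suppose instead that $w\ne1$ in a quotient $\bar\Gamma$ of $\Gamma$. Let $M=k\bar\Gamma$, with $x_j$ acting as the $j$-th generator. By (3), the sentence $\sigma_w$ fails in $FM$.

So $\sigma_w$ holds in all modules if and only if $w=1$ in $\Gamma$. By the Novikov–Boone theorem we may choose $\Gamma$ with unsolvable word problem. This proves the first assertion.

Now suppose that $\sigma_w$ fails in a finite-dimensional module. Then $w$ is nontrivial in the finitely generated linear group generated by the $T_j$. This group is residually finite by Malcev's theorem, so $w$ survives in a finite quotient of $\Gamma$. Conversely, if $w$ survives in a finite quotient $\bar\Gamma$, then $\sigma_w$ fails in the finite-dimensional module $F(k\bar\Gamma)$.

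So $\sigma_w$ holds in all finite-dimensional modules if and only if $w$ is trivial in every finite quotient of $\Gamma$. Slobodskoi constructed a finitely presented group for which this property of words is undecidable ([Sl]; see also [BW]). This proves the second assertion. ∎
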